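\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\emph{(\roman*)}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\dashto}{\dashrightarrow}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\NS}{NS}

\title[Approximate Stabilisation of Rational Surface Maps]{Approximate Stabilisation of Rational Surface Maps and the Well-Ordering of Dynamical Degrees}
\author{Claude}
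\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rational surface map need not be birationally conjugate to an algebraically stable one. We show that the resulting error in computing its dynamical degree $\lambda_1$ can always be reduced to a universal constant. Every dominant rational self-map of a complex rational surface has a smooth model of Picard rank $10$ on which, for every $n$, the $n$th iterate has spectral radius at most $\frac72\lambda_1^n$. The constant improves to $1+\varepsilon$ in Picard rank $10+O(\lambda_1/\varepsilon^2)$. Outside an explicit class for which $\lambda_1$ is an integer, the map is conjugate to a plane map $g$ with $\deg g^n\le 81\lambda_1^{n+1}$, and with $\deg g^n\le 81\lambda_1^n$ in the birational case. Both exponents are optimal. We deduce that the dynamical degrees of all rational surface maps, invertible or not, form a closed well-ordered set of order type $\omega^\omega$.
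\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\dashto X$ be a dominant rational self-map of a smooth projective surface. Its two basic invariants are the topological degree $\lambda_2(f)$ and the first dynamical degree
\[\lambda_1(f)=\lim_{n\to\infty}\|(f^n)^*\|^{1/n},\]
where $(f^n)^*$ acts on the N\'eron--Severi group. Write $\rho(f)$ for the spectral radius of $f^*$. One always has $\lambda_1(f)^n\le\rho(f^n)$, and equality holds when $f$ is \emph{algebraically stable}, that is, when $(f^n)^*=(f^*)^n$ for all $n$. The left side is a birational invariant and the right side is not, so one tries to close the gap by changing coordinates. This paper asks how far it can be closed for an arbitrary map, and how complicated the new surface has to be.

Throughout, surfaces are smooth, irreducible and projective over an algebraically closed field. Rational maps between them are dominant and separable. The last condition is automatic in characteristic zero.

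\begin{defn}
A \emph{model} of $X$ is a surface $Y$ with a birational map $\phi:Y\dashto X$. We write $f_Y=\phi^{-1}\circ f\circ\phi$. We set $\ell(f)=1$ if $f$ is birational, and $\ell(f)=\lambda_1(f)$ otherwise.
\end{defn}

Stable models exist for birational maps by Diller and Favre \cite{DF}, for iterates of polynomial maps of $\CC^2$ by Favre and Jonsson \cite{FJ}, and for skew products on ruled surfaces with no superattracting cycle in the base by Birkett \cite{Bir2}. In \cite{Bir1}, which is our starting point, Birkett shows that a map which can be stabilised by blowups has a unique minimal such stabilisation, and that some maps can only be stabilised if one also blows down. Many maps have no stable model at all \cite{Fav,DL,Bir2}. For the maps of Bell, Diller and Jonsson \cite{BDJ} the number $\lambda_1(f)$ is transcendental, so $\rho(f_Y^n)>\lambda_1(f)^n$ for every $Y$ and every $n\ge1$.

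For an arbitrary map, the work of Boucksom, Favre and Jonsson \cite{BFJ} shows that $\rho(f_Y)$ tends to $\lambda_1(f)$ along a suitable sequence of blowups. It gives no control on how many are needed. Our first theorem says that, once blowdowns are allowed, there is a bound which is uniform in the map and in the iterate.

\begin{thm}\label{thm:main}
Let $f:X\dashto X$ be a rational map on a rational surface.
\begin{enumerate}
\item There is a model $Y$ of Picard rank $10$ such that
\[\lambda_1(f)^n\le\rho(f_Y^n)\le\tfrac72\,\lambda_1(f)^n\qquad\text{for all }n\ge1.\]
\item For every $N\ge1$ there is a model $Y$ of Picard rank $10+N$ such that
\[\lambda_1(f)^n\le\rho(f_Y^n)\le\Bigl(1+4\sqrt{\ell(f)/N}\Bigr)\lambda_1(f)^n\qquad\text{for all }n\ge1.\]
\end{enumerate}
In both cases the inequalities remain true after any further blowups of $Y$.
\end{thm}

With $9$ in place of $10$, no constant would do (Example \ref{ex:ten}). On a surface which is not rational, any minimal model gives equality (Proposition \ref{prop:irrational}). The theorem does not follow from \cite{DF} even for birational maps. Quadratic Cremona maps already have infinitely many dynamical degrees \cite{BK}, so they do not have stable models of bounded Picard rank.

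One can also ask for a good model on $\PP^2$ itself, where $\rho(g^n)=\deg g^n$ and stability means exactly that $\deg g^n=\lambda_1(g)^n$ for all $n$. Here some maps must be set aside.

\begin{defn}
A \emph{cusp} of a rational surface is a divisor class $G$ on a model $Y$, where either $Y$ is a Hirzebruch surface and $G$ is the class of a fibre, or $Y$ has Picard rank $10$ and $G=-K_Y$. We say $f$ is \emph{cuspidal} iff for some cusp the class $\pi_2^*G$ is a multiple of $\pi_1^*G$, where $\pi_1,\pi_2$ are the projections from a desingularised graph of $f_Y$.
\end{defn}

The typical cuspidal maps are those preserving a ruling or a Halphen pencil. If $f$ is cuspidal then $\lambda_1(f)$ is an integer dividing $\lambda_2(f)$, by Proposition \ref{prop:isotropic}. Hence the next theorem applies whenever $\lambda_1(f)>\lambda_2(f)$, and whenever $\lambda_1(f)\notin\ZZ$.

\begin{thm}\label{thm:plane}
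Let $f:\PP^2\dashto\PP^2$ be a rational map which is not cuspidal. Then $f$ is birationally conjugate to a map $g:\PP^2\dashto\PP^2$ such that
\[\lambda_1(f)^n\le\deg g^n\le81\,\ell(f)\,\lambda_1(f)^n\qquad\text{for all }n\ge1.\]
In particular $\deg g\le81\lambda_1(f)^2$, and $\deg g\le81\lambda_1(f)$ if $f$ is birational.
\end{thm}

The closest earlier result is due to Blanc and Cantat \cite[Theorem C]{BC}. They prove that a \emph{birational} plane map with $\lambda_1>1$ has a conjugate of degree at most $e^{18}\lambda_1^{345}$, and at most $4700\lambda_1^5$ when $\lambda_1\ge10^6$. Theorem \ref{thm:plane} lowers these exponents to $1$, which is clearly the least possible. For non-invertible maps we know of no earlier bound. In that case the exponent $2$ is optimal (Example \ref{ex:square}), and cuspidal maps satisfy no bound at all (Example \ref{ex:cuspidal}).

Theorem \ref{thm:plane} places the non-cuspidal maps of bounded dynamical degree in finitely many algebraic families, up to conjugacy. This determines the order structure of the set of all dynamical degrees.

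\begin{thm}\label{thm:spectrum}
Let $\Lambda\subset\RR$ be the set of all $\lambda_1(f)$, where $f$ ranges over the rational self-maps of all surfaces over all algebraically closed fields. Then $\Lambda$ is closed and well ordered, of order type $\omega^\omega$. The same holds for the subset $\Lambda_\CC$ given by complex surfaces.
\end{thm}

For birational maps the well-ordering is due to Blanc and Cantat \cite[Theorems B and D]{BC} and the order type to Bot \cite{Bot}. Xie \cite{Xie1,Xie2} proved that dynamical degrees are lower semicontinuous, which gives well-ordering within a single algebraic family. The point of Theorem \ref{thm:spectrum} is that it assumes neither invertibility nor a bound on the degree.

\begin{cor}
The set $\Lambda$ is nowhere dense. For each $x\in\RR$ there is an $\varepsilon>0$ such that no surface map has its first dynamical degree in $(x,x+\varepsilon)$. There is a smallest transcendental number in $\Lambda$.
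\end{cor}

\begin{proof}
The elements of $\Lambda$ greater than $x$ have a least member. This gives the second statement, which implies the first. The transcendental elements form a non-empty subset by \cite{BDJ}, so they too have a least member.
\end{proof}

The proofs take place in the Picard--Manin space. As in \cite{BC}, we find a class that $f$ moves as little as possible, and choose a model adapted to it by a reduction in the style of Noether. Blanc and Cantat take a class on the axis of $f$ and use that birational maps preserve the canonical class. Ramification destroys that invariance. What survives is that the inequality $K\cdot\alpha\le0$ is preserved by \emph{pushforward}, so we build our class from forward images of a line. The key estimate, Proposition \ref{prop:reduction}, shows that every nef class of positive square satisfying this inequality is uniformly close to a class on a surface of Picard rank $10$.

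Section \ref{sec:back} recalls the Picard--Manin space and proves some preliminary facts. Section \ref{sec:adm} contains the reduction. Theorems \ref{thm:plane}, \ref{thm:main} and \ref{thm:spectrum} are proved in Sections \ref{sec:plane}, \ref{sec:approx} and \ref{sec:spectrum} respectively, and Section \ref{sec:ex} gives the examples.

Finally, a convex set defined by the same anticanonical inequality was studied by Lonjou \cite{Lon} in her construction of a Voronoi tessellation for the Cremona group. We also stress that our results do not decide which maps can be stabilised exactly; see Remark \ref{rmk:weaker}.

\section{Background}\label{sec:back}

We begin with the Picard--Manin space, for which see \cite{BFJ,Can,BC}. Its construction only uses the elimination of indeterminacy and the Hodge index theorem, so it is valid in any characteristic.

Fix a surface $X$. For a model $Y$ write $N(Y)=\NS(Y)\otimes\RR$. Pullback by birational morphisms preserves the intersection form, and we regard all the $N(Y)$ as subspaces of their direct limit. A class is \emph{integral} (resp.\ \emph{effective}) iff it is the class of a divisor (resp.\ an effective divisor) on some model.

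Let $\cB(Y)$ be the set of points of $Y$, including infinitely near points, and for $p\in\cB(Y)$ let $E_p$ be the class of the total exceptional divisor over $p$. The $E_p$ have square $-1$ and are orthogonal to each other and to $N(Y)$. The \emph{Picard--Manin space} $\cZ$ is the completion of the direct limit which consists of the classes
\[\alpha=\alpha_Y-\sum_{p\in\cB(Y)}m_p(\alpha)E_p,\qquad\alpha_Y\in N(Y),\quad\sum_pm_p(\alpha)^2<\infty.\]
Thus $\alpha_Y$ is the orthogonal projection of $\alpha$ to $N(Y)$, the \emph{multiplicity} $m_p(\alpha)$ equals $\alpha\cdot E_p$, and
\begin{equation}\label{eq:square}
\alpha_Y^2=\alpha^2+\sum_{p\in\cB(Y)}m_p(\alpha)^2.
\end{equation}
Fix an ample real class $H$ with $H^2=1$ on some model. When $X$ is rational we take the class of a line on a model isomorphic to $\PP^2$. Then $\|\alpha\|^2=2(\alpha\cdot H)^2-\alpha^2$ makes $\cZ$ a Hilbert space. Neither $\cZ$ nor its topology depends on $Y$ or $H$.

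The \emph{positive cone} $\cP=\{\alpha:\alpha^2\ge0,\ \alpha\cdot H\ge0\}$ is closed, convex and self-dual. In its definition $H$ may be replaced by any class of positive square in $\cP$, so by \eqref{eq:square} it is preserved by each projection $\alpha\mapsto\alpha_Y$. We write $\alpha\preceq\beta$ iff $\beta-\alpha\in\cP$. If $\alpha,\beta,\gamma\in\cP$ and $\alpha^2=1$, the Cauchy--Schwarz inequality in the negative definite space $\alpha^\perp$ gives
\begin{equation}\label{eq:lorentz}
\sqrt{\beta^2\,\gamma^2}\le\beta\cdot\gamma\le2(\alpha\cdot\beta)(\alpha\cdot\gamma).
\end{equation}
It also shows that two non-zero orthogonal classes in $\cP$ are proportional and have square zero.

A class $\alpha$ is \emph{nef} iff it meets every effective class non-negatively, or equivalently iff every $\alpha_Y$ is nef. Nef classes lie in $\cP$. They satisfy $m_p(\alpha)\ge m_q(\alpha)\ge0$ whenever $q$ is infinitely near to $p$.

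A rational map $f:X\dashto X$ induces a bounded operator $f^*$ on $\cZ$. To compute it on $N(Y)$, one pulls back to a model $Z$ for which $f:Z\to Y$ is a morphism. Its adjoint for the intersection form is written $f_*$. On $\cZ$ we have
\[(f^n)^*=(f^*)^n,\qquad f^*\alpha\cdot f^*\beta=\lambda_2(f)\,\alpha\cdot\beta,\qquad f_*f^*=\lambda_2(f).\]
The operator $f^*$ preserves $\cP$, integral classes and effective classes. By duality $f_*$ preserves $\cP$ and nef classes. From now on $f^*$ and $f_*$ denote these operators, while the usual pullback on $N(Y)$ is $f_Y^*\beta=(f^*\beta)_Y$. The latter has adjoint $\beta\mapsto(f_*\beta)_Y$. Applying \eqref{eq:lorentz} to $H$ and $(f^n)^*H$ shows that $\lambda_2(f)\le\lambda_1(f)^2$.

\begin{prop}\label{prop:radius}
For every model $Y$ we have $\lambda_1(f)\le\rho(f_Y)$. Suppose further that $\alpha\in\cP$ satisfies $\alpha^2=1$, $\alpha_Y^2\le1+\tau$ and $f_*\alpha\preceq M\alpha$. Then
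\[\rho(f_Y)\le\bigl(1+\tau+\sqrt{\tau+\tau^2}\,\bigr)M.\]
\end{prop}

\begin{proof}
Let $A\in N(Y)$ be ample. If $B\in N(Y)$ is nef, then $f^*B$ and $f_Y^*B$ are nef, and $f_Y^*B-f^*B$ is a non-negative combination of the $E_p$. Hence
\[B\cdot f_*^jA=f^*B\cdot f_*^{j-1}A\le f_Y^*B\cdot f_*^{j-1}A.\]
By induction $(f^n)^*A\cdot A\le(f_Y^*)^nA\cdot A$, which gives the first claim.

For the second we may assume $\alpha_Y^2=1+\tau$. Put $t=1+\tau+\sqrt{\tau+\tau^2}$. Since $\alpha\cdot\alpha_Y=\alpha_Y^2$, we find $(t\alpha-\alpha_Y)^2=0$ and $(t\alpha-\alpha_Y)\cdot\alpha\ge0$. So $\alpha_Y\preceq t\alpha$. Applying $f_*$ and then projecting gives $(f_*\alpha_Y)_Y\preceq tM\alpha_Y$. The adjoint of $f_Y^*$ preserves the closed strictly convex cone $\cP\cap N(Y)$, and $\alpha_Y$ is an interior point of that cone. Its spectral radius is therefore at most $tM$.
\end{proof}

\begin{prop}\label{prop:isotropic}
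Let $G\in\cP\cap N(Y)$ be a non-zero integral class with $f^*G\cdot G=0$. Then $f^*G=cG$ for a positive integer $c$ dividing $\lambda_2(f)$. Moreover $\lambda_1(f)=\max\{c,\lambda_2(f)/c\}$, and $\rho(f_Y^n)=\lambda_1(f)^n$ for all $n\ge1$.
\end{prop}

\begin{proof}
The classes $G$ and $f^*G$ are non-zero, orthogonal and in $\cP$. So $G^2=0$ and $f^*G=cG$ with $c>0$ rational. Then $f_*G=c'G$ with $cc'=\lambda_2(f)$. It follows that $f_Y^*$ preserves the flag $\RR G\subseteq G^\perp\subset N(Y)$, acting by $c$ on $\RR G$ and by $c'$ on $N(Y)/G^\perp$. Being rational eigenvalues of an integer matrix, $c$ and $c'$ are integers.

The intersection form is negative definite on $G^\perp/\RR G$, and by \eqref{eq:square}
\[-(f_Y^*\beta)^2\le-(f^*\beta)^2=-cc'\beta^2.\]
So the eigenvalues on this quotient have modulus at most $\sqrt{cc'}$, and $\rho(f_Y)=\max\{c,c'\}$. The same argument gives $\rho(f_Y^n)=\max\{c,c'\}^n$. Therefore
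\[\lambda_1(f)\le\max\{c,c'\}\le\|(f_Y^n)^*\|^{1/n}\]
for any operator norm, and we let $n\to\infty$.
\end{proof}

The next inequality is due to Xie \cite{Xie2}, and sharpens the Key Lemma of \cite{Xie1}. We include a short proof by his method of recursive inequalities.

\begin{lem}[Xie]\label{lem:xie}
Every $f:\PP^2\dashto\PP^2$ satisfies $\lambda_1(f)\ge\deg f^2/(4\deg f)$.
\end{lem}

\begin{proof}
Write $H_n=(f^n)^*H$, $d_n=H_n\cdot H$ and $\mu=d_2/(4d_1)$. Since $\lambda_1(f)^2\ge\lambda_2(f)$ we may assume $\mu^2\ge\lambda_2(f)$. The class $\gamma=H_2+\mu^2H$ satisfies $\gamma^2\ge2\mu^2d_2$ and $\gamma\cdot H_1=(\lambda_2(f)+\mu^2)d_1\le2\mu^2d_1$. So $\gamma^2\ge4\mu\,\gamma\cdot H_1$. Thus $\gamma-2\mu H_1$ has non-negative square and meets $\gamma$ non-negatively, so it lies in $\cP$. Applying $(f^n)^*$ and intersecting with $H$ gives
\[d_{n+2}-\mu d_{n+1}\ge\mu(d_{n+1}-\mu d_n).\]
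As $d_2\ge\mu d_1$, we get $d_{n+1}\ge\mu d_n$ for all $n\ge1$.
\end{proof}

We shall take limits of maps in the Zariski topology, as in \cite{BC,Xie1}. The triples of ternary forms of degree $d$ which have no common factor and define a dominant separable map make up an open subscheme of a projective space over $\ZZ$. Let $R_D$ be the disjoint union of these schemes for $d\le D$. It is noetherian and of finite dimension.

A point $z\in R_D$ defines a plane map $g_z$ over the algebraic closure of its residue field. Conversely, each plane map of degree at most $D$ is obtained from some $g_z$ by extension of scalars, which does not change the degrees of the iterates.

\begin{prop}\label{prop:limit}
Every sequence in $R_D$ has a subsequence $(z_i)$ for which there is a point $\eta\in R_D$ with the following properties.
\begin{enumerate}
\item Each $z_i$ lies in the closure of $\eta$.
\item For each $n$ we have $\deg g_{z_i}^n\le\deg g_\eta^n$ for all $i$, with equality for all large $i$.
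\item $\lambda_1(g_{z_i})\le\lambda_1(g_\eta)$ for all $i$, and $\lambda_1(g_{z_i})\to\lambda_1(g_\eta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a closed set $V$ which is minimal among those containing infinitely many terms of the sequence, and keep only those terms. By minimality $V$ is irreducible, and each proper closed subset of $V$ contains only finitely many terms. Let $\eta$ be the generic point of $V$.

If $g_z$ has degree $d$, then $\deg g_z^n\le j$ iff the three forms of degree $d^n$ obtained by composition have a common factor of degree at least $d^n-j$. This is a closed condition on $z$. So $\deg g_z^n$ attains its maximum over $V$ on an open subset containing $\eta$. This proves (ii) and the inequality in (iii). By (ii) and Lemma \ref{lem:xie} applied to $g_{z_i}^n$,
\[\liminf_{i\to\infty}\lambda_1(g_{z_i})\ge\left(\frac{\deg g_\eta^{2n}}{4\deg g_\eta^n}\right)^{1/n}\]
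for every $n$. The right side tends to $\lambda_1(g_\eta)$.
\end{proof}

\section{Admissible Classes}\label{sec:adm}

In this section $X$ is rational.

\begin{defn}
A class $\alpha\in\cZ$ is \emph{admissible} iff it is nef and $K_Y\cdot\alpha\le0$ for every model $Y$.
\end{defn}

The admissible classes form a weakly closed convex cone. This cone contains $H$. Indeed, if $Z$ dominates both $Y$ and $\PP^2$ then $K_Z-K_Y$ is effective, so $K_Y\cdot H\le K_Z\cdot H=-3$.

\begin{lem}\label{lem:push}
If $\alpha$ is admissible then so is $f_*\alpha$.
\end{lem}

\begin{proof}
We know that $f_*\alpha$ is nef. Given $Y$, choose a model $Z$ such that $f:Z\to Y$ is a morphism. Since $f$ is separable, $K_Z-f^*K_Y$ is effective. Hence $K_Y\cdot f_*\alpha=f^*K_Y\cdot\alpha\le K_Z\cdot\alpha\le0$.
\end{proof}

The next lemma is the two-dimensional minimal model programme with scaling, applied to a class in $\cZ$ rather than to a linear system. The number $s$ plays the role of the Sarkisov degree.

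\begin{lem}\label{lem:mmp}
Let $\alpha$ be nef with $\alpha^2>0$. There exist a model $S$ and a number $s>0$ such that $m_p(\alpha)\le s$ for all $p\in\cB(S)$, and either
\begin{enumerate}
\item $S\cong\PP^2$ and $\alpha_S=-sK_S$; or
\item $S$ is a Hirzebruch surface with fibre class $F$, and $\alpha_S=-sK_S+bF$ for some $b\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a model $Y$ and $s>0$, consider the conditions
\[\text{(a)}\quad m_p(\alpha)\le s\ \text{ for all }p\in\cB(Y);\qquad\qquad\text{(b)}\quad\alpha_Y+sK_Y\text{ is nef}.\]
Each is preserved by contracting a $(-1)$-curve $C$ with $\alpha\cdot C\le s$.

We first show that both can be met. Choose $s>0$ so small that $\alpha-3sH\in\cP$. Only finitely many points over $\PP^2$ have multiplicity greater than $s$, so some model satisfies (a). Take such a model $Y$ of least Picard rank. If $B\in N(Y)$ is nef and $Z$ dominates $Y$ and $\PP^2$, then $K_Y\cdot B=K_Z\cdot B\ge-3H\cdot B$. Hence
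\[(\alpha_Y+sK_Y)\cdot B\ge(\alpha-3sH)\cdot B\ge0.\]
So an irreducible curve $C$ with $(\alpha_Y+sK_Y)\cdot C<0$ is not nef, which means $C^2<0$. It also has $K_Y\cdot C<0$. It is then a $(-1)$-curve with $\alpha\cdot C<s$, contradicting minimality. Thus (b) holds.

Among all pairs satisfying (a) and (b), choose $(S,s)$ with $S$ of least Picard rank. Since $K_S$ is not nef, we may increase $s$ until it is maximal subject to (b), and this preserves (a). By the cone theorem \cite[Theorems 1.24 and 1.28]{KM}, the closed cone of curves of $S$ is generated by its $K_S$-non-negative part together with extremal curves $C$. Each such $C$ is a $(-1)$-curve, a fibre of a $\PP^1$-bundle structure on $S$, or a line in $S\cong\PP^2$.

For every $s'\in(s,s+1)$, one of these curves satisfies $(\alpha_S+s'K_S)\cdot C<0$. Then $0\le\alpha_S\cdot C\le3(s+1)$ and $C^2\ge-1$. As $\alpha_S^2>0$, the Hodge index theorem leaves finitely many possibilities for the class of $C$. Letting $s'\to s$, we obtain an extremal curve with $(\alpha_S+sK_S)\cdot C=0$. It is not a $(-1)$-curve, by minimality of $S$. If it is a line we are in case (i). If it is a fibre $F$, then the nef class $\alpha_S+sK_S$ is orthogonal to $F$, and we are in case (ii).
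\end{proof}

We now bring in admissibility. All three theorems rest on the following estimate.

\begin{prop}\label{prop:reduction}
Let $\alpha$ be admissible with $\alpha^2=1$, and let $S$ and $s$ be as in Lemma \ref{lem:mmp}. There are models $W_0,W_1,\dots$, with $W_N$ of Picard rank $10+N$, such that
\[0\le-K_{W_0}\cdot\alpha\le\frac1s,\qquad\alpha_{W_N}^2\le2\quad(N\ge0),\qquad\alpha_{W_N}^2\le1+\frac1{4Ns^2}\quad(N\ge1).\]
There is also a model isomorphic to $\PP^2$ whose line class $L$ satisfies $L\cdot\alpha\le4s+1/s$.
\end{prop}

\begin{proof}
Put $b=0$ if $S\cong\PP^2$, and let $r=K_S^2\in\{8,9\}$. In both cases
\[-K_S\cdot\alpha=rs+2b,\qquad\alpha_S^2=rs^2+4bs.\]
Starting from $S$, repeatedly blow up a point of greatest multiplicity. Such a point exists on the current surface because the multiplicities are square summable and do not increase on passing to infinitely near points. We obtain multiplicities $s\ge m_1\ge m_2\ge\cdots\ge0$, and every point of $\cB(S)$ of positive multiplicity is eventually blown up. Let $W_N$ be the surface reached after $r+N$ blowups, and set
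\[\sigma=-K_{W_0}\cdot\alpha=2b+\sum_{i\le r}(s-m_i)\ge0.\]
The inequalities $K_{W_N}\cdot\alpha\le0$ say that $\sum_{i>r}m_i\le\sigma$. Hence by \eqref{eq:square}
\begin{equation}\label{eq:upper}
\alpha_{W_0}^2=1+\sum_{i>r}m_i^2\le1+m_r\sigma.
\end{equation}
Computing on $W_0$ instead, we find
\begin{equation}\label{eq:lower}
\alpha_{W_0}^2=4bs+\sum_{i\le r}(s+m_i)(s-m_i)\ge(s+m_r)\sigma.
\end{equation}
Together \eqref{eq:upper} and \eqref{eq:lower} give $s\sigma\le1$. Since $m_r\le s$, it follows that $\alpha_{W_N}^2\le\alpha_{W_0}^2\le2$. For $N\ge1$ put $u=m_{r+N}$. Then $\sum_{i>r+N}m_i\le\sigma-Nu$, so
\[\alpha_{W_N}^2-1=\sum_{i>r+N}m_i^2\le u(\sigma-Nu)\le\frac{\sigma^2}{4N}\le\frac1{4Ns^2}.\]

It remains to find $L$. If $S\cong\PP^2$, its line class has $L\cdot\alpha=3s$. Otherwise let $S\cong\FF_a$, and let $C$ be a section with $C^2=-a$. Then
\[\alpha\cdot F=2s,\qquad\alpha\cdot C=(2-a)s+b\ge0.\]
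If $a\ge1$, perform elementary transformations at $a-1$ general points $q_j$ to reach $\FF_1$, and contract $C$. The line class of the resulting plane is $L=C+aF-\sum_jE_{q_j}$. Thus $L\cdot\alpha\le(2+a)s+b\le4s+2b$. If $a=0$, blow up a point $q$ and contract the two rulings through it. Then $L=C+F-E_q$ and $L\cdot\alpha\le4s+b$. In both cases we conclude using $2b\le\sigma\le1/s$.
\end{proof}

To use the last two bounds we must keep $s$ away from $0$ and $\infty$. The two kinds of cusp correspond to these two ways of degenerating.

\begin{defn}
Let $\ell\ge1$. A class $\alpha\in\cP$ of positive square is \emph{$\ell$-thick} iff $2\ell\,(G\cdot\alpha)^2\ge\alpha^2$ for every cusp $G$.
\end{defn}

\begin{cor}\label{cor:thick}
If the class $\alpha$ in Proposition \ref{prop:reduction} is $\ell$-thick, then
\[2(L\cdot\alpha)^2\le81\ell\qquad\text{and}\qquad\alpha_{W_N}^2\le1+\frac{9\ell}{4N}\quad(N\ge1).\]
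\end{cor}

\begin{proof}
The cusp $-K_{W_0}$ gives $s^2\le2\ell$. If $S$ is a Hirzebruch surface, the cusp $F$ gives $8\ell s^2\ge1$. If $S\cong\PP^2$ then $9s^2=\alpha_S^2\ge1$. So $1/(9\ell)\le s^2\le2\ell$ in either case, and the second inequality follows. The quantity $(4s+1/s)^2=16s^2+8+s^{-2}$ is a convex function of $s^2$. At the two ends of this interval it is at most $19\ell$ and $\frac{81}2\ell$ respectively, which gives the first inequality.
\end{proof}

\section{Plane Models}\label{sec:plane}

We continue to assume that $X$ is rational. Every cusp is a non-zero integral class of square zero. It lies in $\cP$, because a fibre is nef and $-K_Y\cdot H\ge3$. By definition $f$ is cuspidal iff $f^*G$ is proportional to $G$ for some cusp $G$. Since intersection numbers of integral classes are integers, a map which is not cuspidal satisfies
\begin{equation}\label{eq:noncusp}
f^*G\cdot G\ge1\quad\text{for every cusp }G.
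\end{equation}

\begin{lem}\label{lem:thick}
Suppose $f$ is not cuspidal. Let $\alpha$ be an admissible class of positive square with $f_*^n\alpha\preceq M_n\alpha$ for all $n\ge1$, where $M_n\ge1$. Then $\alpha$ is $M_1$-thick. If $f$ is birational, there is a $1$-thick class satisfying the same hypotheses as $\alpha$.
\end{lem}

\begin{proof}
Scale so that $\alpha^2=1$. For any cusp $G$ we have $f^*G\cdot\alpha=G\cdot f_*\alpha\le M_1\,G\cdot\alpha$. By \eqref{eq:noncusp} and \eqref{eq:lorentz},
\[1\le f^*G\cdot G\le2(f^*G\cdot\alpha)(G\cdot\alpha)\le2M_1(G\cdot\alpha)^2.\]
This is the first claim.

For a cusp $G$ consider the open set $U_G=\{\beta\in\cP:2(G\cdot\beta)^2<\beta^2\}$. We claim these sets are pairwise disjoint. If $U_G$ meets $U_{G'}$, then $G\cdot G'<1$ by \eqref{eq:lorentz}. So $G\cdot G'=0$ and $G'=tG$ with $t>0$. Every cusp has intersection number $1$ with some integral class, namely a section or a $(-1)$-curve. Hence $t$ and $1/t$ are integers, and $G=G'$.

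Now let $f$ be birational, so that $f^*$ is an isometry which permutes the cusps and has inverse $f_*$. By Lemma \ref{lem:push}, every class on the segment from $\alpha$ to $f_*\alpha$ satisfies the hypotheses of the present lemma. If none of them is $1$-thick, then the segment is covered by the sets $U_G$. Being connected, it lies in a single $U_G$. But $f_*\alpha\in U_G$ means $\alpha\in U_{f^*G}$. So $f^*G=G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Write $\lambda=\lambda_1(f)$. The lower bound holds for every conjugate, by Proposition \ref{prop:radius}. For $\mu>\lambda$ define
\[\alpha_\mu=\sum_{j\ge0}\mu^{-j}f_*^jH.\]
The series converges because $\|f_*^jH\|\le\sqrt2\,f_*^jH\cdot H=\sqrt2\deg f^j$. Its sum is admissible by Lemma \ref{lem:push}, and has positive square since $H\preceq\alpha_\mu$. Moreover $f_*\alpha_\mu=\mu\alpha_\mu-\mu H\preceq\mu\alpha_\mu$, so $f_*^n\alpha_\mu\preceq\mu^n\alpha_\mu$ for all $n$.

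Put $\ell_\mu=1$ if $f$ is birational and $\ell_\mu=\mu$ otherwise. Lemma \ref{lem:thick} provides an $\ell_\mu$-thick admissible class $\alpha$ with $\alpha^2=1$ and $f_*^n\alpha\preceq\mu^n\alpha$ for all $n$. Let $L$ be as in Proposition \ref{prop:reduction}, and let $h_\mu$ be the conjugate of $f$ on the corresponding plane. By \eqref{eq:lorentz} and Corollary \ref{cor:thick},
\begin{equation}\label{eq:mu}
\deg h_\mu^n=(f^n)^*L\cdot L\le2(L\cdot f_*^n\alpha)(L\cdot\alpha)\le2\mu^n(L\cdot\alpha)^2\le81\ell_\mu\mu^n.
\end{equation}

It remains to replace $\mu$ by $\lambda$. Choose $\mu_i$ decreasing to $\lambda$. The maps $h_{\mu_i}$ have bounded degree by \eqref{eq:mu}, so they define points $z_i$ of some $R_D$. Pass to a subsequence and take $\eta$ as in Proposition \ref{prop:limit}. For each $n$, and \emph{every} index $i$ of the subsequence,
\[\deg h_{\mu_i}^n\le\deg g_\eta^n=\lim_{j\to\infty}\deg h_{\mu_j}^n\le81\ell(f)\lambda^n.\]
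So any of these conjugates $h_{\mu_i}$ will serve as $g$.
\end{proof}

\section{Approximate Stabilisation}\label{sec:approx}

Theorem \ref{thm:plane} lets us improve on the classes $\alpha_\mu$, so that the loss no longer grows with $n$. The eigenclass $\theta$ below is of the kind constructed in \cite{BFJ}. We obtain it by averaging, in order to see that it is admissible.

\begin{lem}\label{lem:uniform}
Let $f$ be a non-cuspidal map on a rational surface, and let $\delta>0$. There is an admissible class $\alpha$ of positive square such that $f_*^n\alpha\preceq(1+\delta)\lambda_1(f)^n\alpha$ for all $n\ge1$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_1(f)$ and $T=\lambda^{-1}f_*$. Take $H$ to be the line class of a plane given by Theorem \ref{thm:plane}. Then $1\le T^nH\cdot H\le81\lambda$ for all $n$, so the sequence $T^nH$ is bounded in $\cZ$. The averages $\theta_m=\frac1m\sum_{j<m}T^jH$ therefore have a weak limit $\theta$ along a subsequence. It is admissible and satisfies $\theta\cdot H\ge1$. Also $T\theta=\theta$, since $T\theta_m-\theta_m=(T^mH-H)/m\to0$. If $\theta^2>0$ we take $\alpha=\theta$.

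Suppose instead that $\theta^2=0$. Then $f^*\theta\cdot\theta=\lambda\theta^2=0$, so $f^*\theta=c\theta$ for some $c>0$. Applying $f_*$ gives $c=\lambda_2(f)/\lambda\le\lambda$. Hence $T^nH\cdot\theta=(c/\lambda)^nH\cdot\theta\le H\cdot\theta$. The classes $\gamma_n=(1+\delta)H-T^nH$ are thus bounded and satisfy $\gamma_n\cdot\theta\ge\delta$.

For $t>0$ the class $\alpha=H+t\theta$ is admissible of positive square, and
\[(1+\delta)\alpha-T^n\alpha=\delta t\theta+\gamma_n.\]
The right side has square at least $2\delta^2t+\gamma_n^2$, and its intersection with $H$ is at least $\delta t+\gamma_n\cdot H$. For $t$ large, both are positive for all $n$ at once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bounds follow from Proposition \ref{prop:radius} applied to $f^n$. If $f$ is cuspidal, the invariant cusp is defined on a model of Picard rank $2$ or $10$. By Proposition \ref{prop:isotropic} we have $\rho(f_Y^n)=\lambda_1(f)^n$ on every model $Y$ dominating that one, and we are done.

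Otherwise let $\delta>0$ and $\ell=(1+\delta)\ell(f)$. By Lemmas \ref{lem:uniform} and \ref{lem:thick}, there is an $\ell$-thick admissible class $\alpha$ with $\alpha^2=1$ and $f_*^n\alpha\preceq(1+\delta)\lambda_1(f)^n\alpha$ for all $n$. Let $Y$ be the model $W_N$ of Proposition \ref{prop:reduction}, or any blowup of it. By that proposition, Corollary \ref{cor:thick} and \eqref{eq:square}, we have $\alpha_Y^2\le1+\tau$, where $\tau=1$ if $N=0$ and $\tau=\min\{1,9\ell/(4N)\}$ if $N\ge1$.

Since $\tau\le1$ we have $\tau+\sqrt{\tau+\tau^2}\le(1+\sqrt2)\sqrt\tau$. Proposition \ref{prop:radius} applied to $f^n$ now gives
\[\rho(f_Y^n)\le(1+\delta)\bigl(1+(1+\sqrt2)\sqrt\tau\,\bigr)\lambda_1(f)^n\qquad\text{for all }n\ge1.\]
Finally $2+\sqrt2<\frac72$ and $\frac32(1+\sqrt2)<4$. So for each $N$, a sufficiently small $\delta$ gives the stated bound.
\end{proof}

For completeness we treat the remaining surfaces, where the argument is standard. We use the Enriques classification, for which see \cite{Bad} in arbitrary characteristic.

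\begin{prop}\label{prop:irrational}
Let $X$ be a surface which is not rational and has no $(-1)$-curves, and let $f:X\dashto X$ be a rational map. Then $\rho(f_X^n)=\lambda_1(f)^n$ for all $n\ge1$, and $\lambda_1(f)$ is the spectral radius of an integer matrix of size at most $22$.
\end{prop}

\begin{proof}
If $X$ has Kodaira dimension $-\infty$, it is ruled over a curve of positive genus, and $f$ preserves the ruling. In Kodaira dimension $1$, pullback by the separable map $f$ is injective on pluricanonical forms, so $f$ preserves the Iitaka fibration. In both cases Proposition \ref{prop:isotropic} applies to the class of a fibre, and $\lambda_1(f)$ is an integer.

In Kodaira dimension $0$ there is a nowhere vanishing pluricanonical form. Its pullback is non-zero and regular, hence is a constant multiple of the same form. So $f$ is \'etale wherever it is defined and contracts no curve. It is therefore algebraically stable \cite[Theorem 1.14]{DF}, and the Picard rank of $X$ is at most $22$.

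In Kodaira dimension $2$ the class $K_X$ is nef of positive square. If $f:Z\to X$ is a morphism from a model dominating $X$, then
\[K_X^2=K_Z\cdot K_X\ge f^*K_X\cdot K_X\ge\sqrt{\lambda_2(f)}\,K_X^2.\]
So $f$ is birational, and hence is an automorphism of the minimal model $X$. It fixes $K_X$, so all its eigenvalues on $N(X)$ have modulus $1$.
\end{proof}

\section{The Dynamical Spectrum}\label{sec:spectrum}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
Fix an integer $M\ge1$, and put $D=81M^2$ and $\Lambda_D=\{\lambda_1(g_z):z\in R_D\}\subset\Lambda$. We claim that all but finitely many elements of $\Lambda\cap[1,M]$ lie in $\Lambda_D$. Theorem \ref{thm:plane} accounts for the non-cuspidal maps of rational surfaces. For any other map, Propositions \ref{prop:isotropic} and \ref{prop:irrational} show that $\lambda_1$ is the spectral radius of an integer matrix of size at most $22$. If it is at most $M$, there are finitely many possible characteristic polynomials. This proves the claim.

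By Proposition \ref{prop:limit}(iii), every sequence in $\Lambda_D$ has a subsequence converging to an element of $\Lambda_D$ which is at least as large as all terms of that subsequence. Hence $\Lambda_D$ is compact and contains no strictly decreasing sequence. Since $M$ is arbitrary, $\Lambda$ is closed and well ordered.

If the points $z_i$ in Proposition \ref{prop:limit} come from complex maps, then the residue field of $\eta$ is finitely generated of characteristic zero. It embeds in $\CC$, so $\lambda_1(g_\eta)\in\Lambda_\CC$. Thus $\Lambda_\CC$ is closed as well.

We turn to the order type. Let $\Lambda_{D,j}$ be the set of $\lambda_1(g_z)$ for which the closure of $z$ in $R_D$ has dimension at least $j$. Suppose $x$ is an accumulation point of $\Lambda_{D,j}$. Write $x=\lim\lambda_1(g_{z_i})$, with $\dim\overline{\{z_i\}}\ge j$ and $\lambda_1(g_{z_i})\ne x$. After passing to a subsequence, Proposition \ref{prop:limit} gives $x=\lambda_1(g_\eta)$, where each $z_i$ is a specialisation of $\eta$ different from $\eta$. Hence $x\in\Lambda_{D,j+1}$.

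By induction the $j$th derived set of $\Lambda_D$ lies in $\Lambda_{D,j}$, so it is empty for $j>\dim R_D$. The same then holds for $\Lambda\cap[1,M]$. A compact well-ordered set of reals is homeomorphic to its ordinal, and an ordinal greater than $\omega^j$ has non-empty $j$th derived set. So every proper initial segment of $\Lambda$ has order type less than $\omega^\omega$, and $\Lambda$ has order type at most $\omega^\omega$.

On the other hand, Bot \cite{Bot} proves that the dynamical degrees of birational maps of $\PP^2_\CC$ form a set of order type $\omega^\omega$. That set is contained in $\Lambda_\CC\subseteq\Lambda$, so both have order type exactly $\omega^\omega$.
\end{proof}

\section{Examples}\label{sec:ex}

All examples are over $\CC$.

\subsection{The Picard Rank}

The number $10$ in Theorem \ref{thm:main} cannot be lowered.

\begin{ex}\label{ex:ten}
Let $W$ be the blowup of $\PP^2$ at the nine base points of a general pencil of cubics. It is an elliptic surface with fibre class $G=-K_W$, and its exceptional curves $E_1,\dots,E_9$ are sections. Let $f$ be the fibrewise translation taking $E_1$ to $E_2$. Then $\lambda_1(f)=1$, but $\rho(f_Y^n)\to\infty$ on every model $Y$ of Picard rank at most $9$.

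Indeed, $f$ is an automorphism of $W$. With $v=E_1-E_2$, its action on $N(W)$ is given by the classical formula
\[(f^n)^*\beta=\beta+n(\beta\cdot G)v+\bigl(n^2\,\beta\cdot G-n\,\beta\cdot v\bigr)G,\]
and it permutes the classes $E_p$ for $p\in\cB(W)$. So $n^{-2}(f^n)^*\beta\to(\beta\cdot G)G$ for all $\beta\in\cZ$. On a model $Y$, the operators $n^{-2}(f_Y^n)^*$ therefore converge to $\beta\mapsto(\beta\cdot G_Y)G_Y$, and $n^{-2}\rho(f_Y^n)\to G_Y^2$. By \eqref{eq:square}, this limit vanishes only if the elliptic pencil has no base points on $Y$. In that case $Y$ dominates the relatively minimal model $W$, and has Picard rank at least $10$.
\end{ex}

\subsection{The Degree Bound}

To bound the degrees of all conjugates from below, we use a ramification curve that no change of coordinates can remove.

\begin{lem}\label{lem:hyper}
Let $f:\CC^2\to\CC^2$ be a dominant polynomial map. Suppose that its Jacobian vanishes along an irreducible curve $C$ which is not contracted, and which is birational to a hyperelliptic curve of genus $\gamma\ge2$. Then every plane map $g$ birationally conjugate to $f$ has $\deg g\ge(\gamma+5)/3$.
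\end{lem}

\begin{proof}
The valuation $\operatorname{ord}_C$ is ramified over the subfield $f^*\CC(x,y)$. Since $C$ is not rational, it appears as a curve $C'$ in the plane on which $g$ acts. The map $g$ is not \'etale at the generic point of $C'$, so $C'$ lies in its Jacobian curve and $\deg C'\le3(\deg g-1)$.

On a hyperelliptic curve, the map given by a special linear system factors through the double cover of $\PP^1$. The lines of the plane therefore cut out a non-special system on the normalisation of $C'$. Riemann--Roch gives $\deg C'\ge\gamma+2$.
\end{proof}

In the next two examples $d\ge6$ is congruent to $2$ modulo $4$, and $P$ is a polynomial of degree $d$ whose derivative has simple roots. The curve $C=\{y^2=P'(x)\}$ is hyperelliptic of genus $d/2-1$.

\begin{ex}\label{ex:square}
Let $f(x,y)=(y,\ xy^2-P(x))$, so that $\lambda_2(f)=d$. Give $x$ weight $1$ and $y$ weight $\sqrt d$. Since $1+2\sqrt d\le d$, composing a polynomial with $f$ multiplies its weighted degree by at most $\sqrt d$. Together with $\lambda_1(f)^2\ge\lambda_2(f)$ this gives $\lambda_1(f)=\sqrt d$. This number is irrational, so $f$ is not cuspidal.

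The Jacobian of $f$ is $P'(x)-y^2$, and $C$ is not contracted. By Lemma \ref{lem:hyper} every plane conjugate $g$ satisfies
\[\deg g>\frac d6=\frac{\lambda_1(f)^2}6.\]
So the factor $\ell(f)$ in Theorem \ref{thm:plane} cannot be replaced by a smaller power of $\lambda_1(f)$.
\end{ex}

\begin{ex}\label{ex:cuspidal}
The map $f(x,y)=(x,\ y^3-3P'(x)y)$ is cuspidal, and $\lambda_1(f)=3$ by Proposition \ref{prop:isotropic}. It is again ramified along $C$, so every plane conjugate has degree greater than $d/6$. Hence for cuspidal maps the least degree of a conjugate is not bounded by any function of $\lambda_1$.
\end{ex}

\begin{rmk}\label{rmk:weaker}
On surfaces other than $\PP^2$, the equalities $\rho(f_Y^n)=\lambda_1(f)^n$ are weaker than algebraic stability. Birkett's map $(x,y)\mapsto(x^2,\ x^4y^{-3}+y^3)$ preserves a ruling, with $c=2$ and $\lambda_2=12$. By Proposition \ref{prop:isotropic} it satisfies $\rho(f_Y^n)=6^n$ on every model where this ruling is a morphism. These include the model of \cite{Bir1} on which no sequence of blowups achieves stability.
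\end{rmk}

\end{document}
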